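\documentclass[10pt,reqno]{amsart}
\usepackage{mathtools,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oP}{\mathbb{P}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\SE}{\mathscr{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\asat}{\alpha_\star}
\newcommand{\hz}{\hat{\zeta}}
\newcommand{\cube}{\{-1,+1\}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

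\title[Efficient storage in the spatially coupled Ising perceptron]{Efficient storage up to capacity\\ in the spatially coupled Ising perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising perceptron in which each of $\alpha N$ gaussian constraints involves a window of $bN$ consecutive spins out of $N$. The case $b=1$ is the classical model. Its capacity is the Krauth--M\'ezard constant $\asat\approx0.833$, and its solutions are believed to be hard to find near that density. We prove that for every $b<1$ a polynomial-time algorithm finds a solution whenever $\alpha<(1-b)\asat$, while no solution exists when $\alpha>\asat$. Thus the gap between existence and efficient search closes as the band narrows. The same holds when half-spaces are replaced by any interval constraint, and for the maximization of any smooth bounded function of the constraints, whatever the pattern of replica symmetry breaking. The algorithm is a message passing iteration that crosses each gap in the support of the Parisi measure by moving a front along the band. The fronts exist because the first-order condition of the Parisi problem is a Maxwell equal-area rule.
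\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\noindent The \emph{spatially coupled Ising perceptron} has two parameters, a density $\alpha>0$ and a bandwidth $b\in(0,1]$. Let $M=\lfloor\alpha N\rfloor$ and $d=\lceil bN\rceil$. For $1\le\mu\le M$ let $I_\mu$ be the window of $d$ consecutive integers starting at $1+\lfloor\mu(N-d)/M\rfloor$. With $g_{\mu,i}$ independent standard gaussians, form the $M\times N$ band matrix
\beq\label{e:band}
A_{\mu,i}=d^{-1/2}g_{\mu,i}\mathbf{1}\{i\in I_\mu\}\,.
\eeq
Given $U\subset\R$, a \emph{solution} is a vector $x\in\cube^N$ with $(Ax)_\mu\in U$ for every $\mu$.

For $b=1$ and $U=[0,\infty)$ this is the classical Ising perceptron. Krauth and M\'ezard \cite{KM} predicted that solutions exist up to an explicit density $\asat\approx0.833$. Ding and Sun \cite{DS} proved the lower bound (with positive probability; see \cite{Xu,NS} for high probability), and Huang \cite{Huang} proved the upper bound. Each proof assumed a numerical condition, and both conditions were verified by Shmalo \cite{Shmalo}. Variational formulas for general perceptron free energies have also appeared \cite{OAI,CM}.

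These results give no way of finding a solution. The algorithms with proved guarantees \cite{KR,LSZ,JL} stop well below $\asat$, and message passing heuristics \cite{BZ,Baldassi} stop a little above $0.7$. The obstruction is thought to be intrinsic. Typical solutions are isolated \cite{GL}, and stable algorithms cannot reliably find isolated solutions \cite{GHLS}. Our main result is that a band structure removes the obstruction, at an arbitrarily small cost in density.

\begin{thm}\label{t:main}
Let $U=[0,\infty)$. If $b\in(0,1)$ and $\alpha<(1-b)\asat$, then there is a polynomial-time algorithm that finds a solution with high probability. If $b\in(0,1]$ and $\alpha>\asat$, then with high probability there is no solution.
\end{thm}

\noindent Here ``with high probability'' refers to $N\to\infty$ with the other parameters fixed. Algorithms are randomized and may depend on those parameters. Arithmetic operations, gaussian samples, and evaluations of fixed smooth functions have unit cost.

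Theorem~\ref{t:main} is a case of a general result, for which we now define the limiting optimum. Identify a probability measure $\zeta$ on $[0,\infty)$ with its distribution function $\zeta(t)=\zeta([0,t])$, and let $\MM$ be the set of finitely supported ones. The Parisi equation and its diffusion are
\beq\label{e:pde}
\Phi_t+\tfrac12\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big)=0\,,\qquad
dH_t=\zeta(t)\Phi_x(t,H_t)\,dt+dB_t\,,\quad H_0=0\,.
\eeq
We use \eqref{e:pde} once for spins and once for constraints. For spins, take $\zeta\in\MM$ and the solution with $\Phi(t,x)=\log(2\cosh x)-t/2$ for $t\ge\max\supp\zeta$. Put
\beq\label{e:spin}
\AAA(\zeta)=\Phi(0,0)\,,\qquad P_\zeta(t)=\E\,\Phi_x(t,H_t)^2\,,\qquad
\SE(\zeta)=\AAA(\zeta)+\frac12\int tP_\zeta(t)\,\zeta(dt)\,,
\eeq
and let $\hz$ be the image of the measure $\zeta$ under the map $P_\zeta$. For constraints, take a probability measure $\nu$ on $[0,1]$ in place of $\zeta$, and a terminal condition $f$ at time $1$. Denote the solution by $V$ and the diffusion by $h$, and put $\BB_f(\nu)=V(0,0)$. Write $C_b^\infty$ for the smooth functions on $\R$ that are bounded together with each derivative. For $u\in C_b^\infty$ define
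\beq\label{e:EE}
\EE(\alpha,u)=\inf_{\beta>0,\ \zeta\in\MM}\ \frac1\beta\bigg(\BB_{\beta u}(\hz)+\frac{\SE(\zeta)}{\alpha}\bigg)\,.
\eeq
Lemma~\ref{l:concave} gives $\SE\ge\log2$, so $\inf u\le\EE(\alpha,u)\le\sup u$ and $\EE$ is nonincreasing in $\alpha$. It is concave in $1/\alpha$, hence continuous.

\begin{thm}\label{t:opt}
Let $u\in C_b^\infty$ and $\epsilon>0$, and write $\mathcal{U}(x)=M^{-1}\sum_\mu u((Ax)_\mu)$.
\begin{enumerate}[a.]
\item\label{t:opt.a} For $b\in(0,1]$, with high probability $\mathcal{U}(x)\le\EE(\alpha,u)+\epsilon$ for all $x\in\cube^N$.
\item\label{t:opt.b} For $b\in(0,1)$, there is an algorithm running in time $O(N^2)$ whose output $x\in\cube^N$ satisfies, with high probability,
\[\mathcal{U}(x)\ge\EE\Big(\frac{\alpha}{1-b},u\Big)-\epsilon\,.\]
\end{enumerate}
\end{thm}

\noindent The two bounds meet as $b\downarrow0$. No assumption is made on the minimizers in \eqref{e:EE}. In particular they may have overlap gaps.

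To pass to hard constraints, fix a smooth nondecreasing function $\omega$ that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. For a closed interval $U\ne\R$ with nonempty interior, possibly a half-line, let
\beq\label{e:alphac}
u_U(x)=-\omega(\dist(x,U))\,,\qquad \alpha_c(U)=\sup\{\alpha:\EE(\alpha,u_U)=0\}\,.
\eeq

\begin{thm}\label{t:sat}
Let $U$ be such an interval. If $b\in(0,1)$ and $\alpha<(1-b)\alpha_c(U)$, then there is a polynomial-time algorithm that finds a solution with high probability. If $b\in(0,1]$ and $\alpha>\alpha_c(U)$, then with high probability there is no solution.
\end{thm}

\noindent The second statement includes $b=1$, so $\alpha_c(U)$ is at least the capacity of the classical model. The proofs of Theorems~\ref{t:opt} and~\ref{t:sat} involve no numerical computation. The computer-assisted work \cite{Shmalo} enters only in the following identification of the constant.

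\begin{proof}[Proof of Theorem~\ref{t:main} assuming Theorem~\ref{t:sat}]
For $\alpha<\asat$ the model with $b=1$ has a solution with probability bounded away from zero \cite{DS,Shmalo}. Hence $\alpha_c\ge\asat$. For the converse, let $Z$ be a standard gaussian and $\Psi(x)=\oP(Z\ge x)$. By the definition of $\asat$ in \cite{DS}, there is $\psi_\star>0$ such that, with $q_\star=\E\tanh^2(\psi_\star^{1/2}Z)$,
\[\E\log\big(2\cosh(\psi_\star^{1/2}Z)\big)-\frac{\psi_\star(1-q_\star)}{2}+\asat B_\star=0\,,\qquad
B_\star=\E\log\Psi\bigg(\frac{-q_\star^{1/2}Z}{(1-q_\star)^{1/2}}\bigg)<0\,.\]
Take $\zeta=\delta_{\psi_\star}$, so that $\hz=\delta_{q_\star}$ and $\SE(\zeta)=-\asat B_\star$. As $\beta\uparrow\infty$ we have $\BB_{\beta u_U}(\hz)\downarrow B_\star$. Therefore $\EE(\alpha,u_U)<0$ for $\alpha>\asat$.
\end{proof}

\begin{rmk}\label{r:symmetric}
For the symmetric perceptron $U=[-\kappa,\kappa]$, the same argument with $\zeta=\delta_0$ and the capacity theorem of \cite{APZ,PX,ALS} gives $\alpha_c=-\log2/\log\oP(|Z|\le\kappa)$. For small $\kappa$ this is of order $1/\log(1/\kappa)$, and already $b=1/2$ allows us to approach half of it. In contrast, when $b=1$ stable algorithms fail at densities of order $\kappa^2\log(1/\kappa)$ \cite{GKPX}.
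\end{rmk}

\noindent The mechanism is as follows. A minimizer of the Parisi problem determines two increasing functions, $P$ for spins and $R$ for constraints. Incremental message passing works as long as it can advance in small steps through fixed points of $R\circ P$. The atoms of $\zeta$ are fixed points, but the points between them generally are not, and there the homogeneous iteration is stuck. In the band model, different locations can be at different stages. Optimality of $\zeta$ forces the area between the two curves to balance across each gap (Section~\ref{s:area}). This produces a profile that joins consecutive atoms and is nearly a fixed point of the coupled system (Section~\ref{s:front}). The translates of this profile form the missing path of fixed points, and the algorithm follows it (Section~\ref{s:amp}). Section~\ref{s:prelim} contains preliminaries and Section~\ref{s:upper} the upper bound. In Section~\ref{s:conclusion} we convert approximate solutions to exact ones.

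\begin{rmk}\label{r:related}
Spatial coupling comes from coding theory. It is known to remove computational gaps in the recovery of a planted signal \cite{KRU,DJM}, and the relation between fronts and equal areas was developed in that setting \cite{KRUwave}. Its use for constraint satisfaction without a planted solution was proposed in \cite{HMU}. It improves algorithmic bounds for random $k$-SAT \cite{AHMU}, and it numerically approaches the optimum in lossy compression \cite{AMV}. For sparse linear equations it lets peeling approach the satisfiability threshold \cite{Walzer}. We know of no earlier proof that it closes the search gap for a nonlinear model such as the perceptron.

Incremental algorithms guided by the Parisi measure are due to Subag \cite{Subag} and Montanari \cite{Montanari}. They were developed further in \cite{AMS}, for perceptrons in \cite{AS,MZ}, and for several species in \cite{HS}. They are proved to reach the optimum when there is no overlap gap. Our upper bound follows the method of Mourrat \cite{Mourrat}, and for $b=1$ we claim no novelty for it; see \cite{OAI,CM}. The concavity in Lemma~\ref{l:concave} is due to Chen, Issa, and Mourrat \cite{CIM}. Reserving a few columns for a final correction is a device from \cite{KR,DS}.
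\end{rmk}

\noindent Our results give no algorithm for $b=1$. We leave open whether the factor $1-b$ can be improved, and whether the same principle holds for sparse models such as random $k$-SAT.

\section{Parisi functionals and block approximation}\label{s:prelim}

\subsection{Basic calculus}
In the next lemma, \eqref{e:pde} is posed on $[0,T]$, with a smooth terminal condition $f$ whose derivatives of order at least one are bounded. For a probability measure $\zeta$ on $[0,T]$ write $\Phi^\zeta$ for the solution and $\Gamma_\zeta(t)=\E\,\Phi^\zeta_x(t,H_t)^2$. The norm $\|\cdot\|_1$ is the $L^1$ norm of distribution functions.

\begin{lem}\label{l:calculus}
The following hold, with constants depending only on $T$ and the bounds on the derivatives of $f$.
\begin{enumerate}[a.]
\item\label{l:calculus.a} The space derivatives of $\Phi$ are bounded, and $|\Phi_x|\le\|f'\|_\infty$. Along the diffusion,
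\[d\Phi_x=\Phi_{xx}\,dB\,,\qquad d\Phi_{xx}=-\zeta\Phi_{xx}^2\,dt+\Phi_{xxx}\,dB\,.\]
\item\label{l:calculus.b} $\Gamma_\zeta$ is nondecreasing and Lipschitz, and $\|\Gamma_\zeta-\Gamma_{\zeta'}\|_\infty\le C\|\zeta-\zeta'\|_1$.
\item\label{l:calculus.c} $\displaystyle\Phi^{\zeta'}(0,0)-\Phi^{\zeta}(0,0)=\frac12\int_0^1\int_0^T(\zeta'-\zeta)(t)\,\Gamma_{\zeta+r(\zeta'-\zeta)}(t)\,dt\,dr$.
\item\label{l:calculus.d} If $f=\beta u$, then $\partial_\beta\Phi(0,0)=\E u(H_T)$.
\item\label{l:calculus.e} With the maximum taken over adapted drifts $v$, and with $0/0=0$,
\[\Phi(0,0)=\max_v\ \E\bigg[f\Big(B_T+\int_0^Tv_t\,dt\Big)-\int_0^T\frac{v_t^2}{2\zeta(t)}\,dt\bigg]\,.\]
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard \cite{AC,JT}; we recall why they need only the stated bounds on $f$. The function $\Phi_x$ solves a viscous Burgers equation, so the maximum principle bounds it. Duhamel's formula and Gronwall's inequality then bound the higher derivatives. It\^o's formula gives the rest of part~\ref{l:calculus.a}, and gives part~\ref{l:calculus.e} after completing the square. The difference $\Phi^{\zeta'}-\Phi^\zeta$ solves a linear equation with source $(\zeta'-\zeta)\Phi_x^2/2$. By the Feynman--Kac formula, this difference and its space derivative are $O(\|\zeta'-\zeta\|_1)$. So is the distance between the two diffusions driven by the same $B$. This proves part~\ref{l:calculus.b}, and the same formula then gives part~\ref{l:calculus.c}. Varying the terminal condition instead gives part~\ref{l:calculus.d}.
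\end{proof}

\noindent For the spin equation write $P=P_\zeta$ and
\beq\label{e:chi}
X(t)=\Phi_x(t,H_t)\,,\qquad\chi(t)=\E\,\Phi_{xx}(t,H_t)\,,\qquad D(q)=\int_q^1\hz(r)\,dr\,.
\eeq
The function $\Phi(t,\cdot)$ is even, and it is strictly convex by Lemma~\ref{l:calculus}\ref{l:calculus.a}.

\begin{lem}\label{l:response}
The function $P$ increases strictly from $P(0)=0$ to $P(\infty)=1$, and the martingale $X$ converges to a sign $X(\infty)$. If $\supp\zeta\subset[0,T]$, then $P'\ge c(T)>0$ on $[0,T]$. Moreover, for $t<t'$,
\beq\label{e:response}
\chi(t)=D(P(t))\,,\qquad\E\big[X(\infty)(B_{t'}-B_t)\big]=\int_t^{t'}\chi\,.
\eeq
\end{lem}

\begin{proof}
Lemma~\ref{l:calculus}\ref{l:calculus.a} gives $P'=\E\,\Phi_{xx}^2\ge\chi^2$ and $\chi'=-\zeta P'$. For $t\le T$ it follows that $\chi(t)\ge\chi(T)\ge\E\cosh^{-2}(|B_T|+T)$. For $t\ge T$ we have $\chi=1-P$, so $P'\ge(1-P)^2$ and $P(\infty)=1$. Since $|X|\le1$, its limit is a sign. Now $\chi(t)=\int_t^\infty\zeta\,dP=D(P(t))$. The last identity is It\^o's isometry.
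\end{proof}

\noindent We set $\chi(\infty)=D(1)=0$.

\subsection{Concavity}
Fix masses $p_1,\ldots,p_k>0$ with sum one. For $\psi$ in the cone $\CC=\{0\le\psi_1\le\dots\le\psi_k\}$ let $\zeta=\sum_jp_j\delta_{\psi_j}$, and write $\AAA(\psi)=\AAA(\zeta)$ and $q_j=P_\zeta(\psi_j)$. By the Cole--Hopf formula these are smooth functions of $\psi$. Lemma~\ref{l:calculus}\ref{l:calculus.c} gives
\beq\label{e:grad}
\partial\AAA/\partial\psi_j=-p_jq_j/2\,.
\eeq
Thus $Q_{jl}=p_j\,\partial q_j/\partial\psi_l$ defines a symmetric matrix.

\begin{lem}\label{l:concave}
Suppose the $\psi_j$ are distinct. Then $Q_{jl}\le0$ for $j\ne l$, and $\sum_lQ_{jl}>0$ for every $j$. Consequently the function
\[\psi'\mapsto\AAA(\psi')+\frac12\sum_jp_jq_j\psi'_j\]
has maximum $\SE(\zeta)$ on $\CC$, and it tends to $-\infty$ as $|\psi'|\to\infty$. In particular $\SE(\zeta)\ge\AAA(0)=\log2$.
\end{lem}

\begin{proof}
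Suppose $\zeta\le\tilde\zeta$ pointwise, with spin solutions $\Phi$ and $\tilde\Phi$. The difference $\Delta=\tilde\Phi_x-\Phi_x$ vanishes at $x=0$ and for large $t$, and it solves
\[\Delta_t+\tfrac12\Delta_{xx}+\tilde\zeta\tilde\Phi_x\Delta_x+\tilde\zeta\Phi_{xx}\Delta+(\tilde\zeta-\zeta)\Phi_x\Phi_{xx}=0\,.\]
The last term is nonnegative for $x\ge0$, so $\Delta\ge0$ there. The reflected diffusion $|H|$ therefore has a larger drift under $\tilde\zeta$, and is stochastically larger. For $l<j$, raising $\psi_l$ lowers the function $\zeta$ and does not change $\Phi(\psi_j,\cdot)$. Since $\Phi_x(\psi_j,x)^2$ increases with $|x|$, we get $Q_{jl}\le0$. Symmetry covers $l>j$.

For $\psi_1\le t\le\psi_j$ let $G(t,x)=\E[X(\psi_j)^2\,|\,H_t=x]$. Raising all the atoms by $r$ replaces $q_j$ by $\E\,G(\psi_1,(\psi_1+r)^{1/2}Z)$, with the same function $G$. The derivative $g=G_x$ is odd in $x$ and solves $g_t+\frac12g_{xx}+(\zeta\Phi_xg)_x=0$, with terminal value $2\Phi_x\Phi_{xx}$. The maximum principle and Hopf's boundary lemma give $g(\psi_1,x)>0$ for $x>0$ and $g_x(\psi_1,0)>0$. (For $j=1$ both are immediate.) The derivative at $r=0$ is $\E[Zg(\psi_1,\psi_1^{1/2}Z)]/(2\psi_1^{1/2})$ if $\psi_1>0$, and $g_x(0,0)/2$ if $\psi_1=0$. In both cases it is positive, so $\sum_lQ_{jl}>0$.

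By diagonal dominance the Hessian $-Q/2$ of $\AAA$ is negative definite wherever the atoms are distinct. The displayed function is therefore concave on $\CC$, and by \eqref{e:grad} its unique maximizer is $\psi$. A continuous concave function on $\CC$ with a unique maximizer tends to $-\infty$ at infinity.
\end{proof}

\subsection{Block approximation}
The \emph{block model} has $L$ row blocks of $m+O(1)$ rows each, and $K=L+w-1$ column blocks of $n$ columns each. Write $a\sim s$ if $a\le s<a+w$. The entries in row block $a$ and column block $s$ are independent centered gaussians of variance $1/(wn)$ if $a\sim s$, and are zero otherwise. We send $n\to\infty$ with $w$ and $L$ fixed and $m/n$ convergent. The case $b=1$ of \eqref{e:band} is the block model with $w=L=1$.

\begin{lem}\label{l:block}
Let $b<1$ and let $w$ be large. Put $n=\lfloor d/w\rfloor$, $L=\lfloor(1-b)w/b\rfloor$, and $m=\lfloor M/L\rfloor$. Then, for large $N$,
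\[(1-O(1/w))N\le Kn\le N\,,\qquad\frac mn=\frac{\alpha}{1-b}+O(1/w)\,.\]
From $A$ and independent gaussians one can construct a block matrix $A'$, padded by $N-Kn$ zero columns, whose distance from $A$ in operator norm is $O(w^{-1/2})$ with high probability. The constants depend only on $\alpha$ and $b$. The same holds if the endpoints of the windows $I_\mu$ are moved by $O(1)$.
\end{lem}

\begin{proof}
The displayed estimates follow from the definitions. Use the same array $g$ for both matrices, sampling afresh the entries not seen in $A$. The window of each row differs between the two models by $O(n)$ positions at each end, and the ratio of the normalizations tends to one. Up to a matrix of norm $o(1)$, therefore, $A-A'$ has independent gaussian entries of variance $O(1/d)$, with $O(n)$ nonzero entries in each row and column. Its norm is $O((n/d)^{1/2})$ with high probability \cite{BvH}.
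\end{proof}

\section{Upper bound}\label{s:upper}

\begin{ppn}\label{p:upper}
In the block model, let $N=Kn$, and let $\alpha$ be the limiting ratio of rows to columns. For $f\in C_b^\infty$ and $\zeta\in\MM$,
\[\limsup_{n\to\infty}\frac1N\,\E\log\sum_{x\in\cube^N}\exp\Big\{\sum_\mu f((Ax)_\mu)\Big\}\le\alpha\BB_f(\hz)+\SE(\zeta)\,.\]
\end{ppn}

\noindent We use the following consequence of Panchenko's ultrametricity theorem \cite{Ultra}; see \cite[Chapters~1--3]{Book}. Consider a sequence of random probability measures $\langle\cdot\rangle$ on unit vectors, whose overlap arrays converge in law to an array satisfying the Ghirlanda--Guerra identities. Then the limiting law $\nu$ of one overlap is supported on $[0,1]$, and the array is a limit of arrays of Ruelle cascades. Hence, for an independent standard gaussian vector $g$,
\beq\label{e:cavity}
\E\log\big\langle e^{f(g\cdot\sigma)}\big\rangle\to\BB_f(\nu)\,.
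\eeq
Indeed $f$ is bounded, so the left-hand side is a continuous function of the law of the array, and on cascades it is given by the Cole--Hopf recursion for \eqref{e:pde}.

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Write $\hz=\sum_{j\le k}p_j\delta_{q_j}$ with $q_1<\dots<q_k$. Fix $\epsilon>0$ and an integer $\ell\ge1$.

\emph{An enriched model.} Let $(v_\gamma)$ be a Ruelle cascade in which the branching level $\gamma\wedge\gamma'\in\{1,\ldots,k\}$ of two sampled leaves has averaged law $(p_j)$. Take one vector $\psi^s\in\CC$ for each column block. For a spin $i$ in block $s=s(i)$, let $z_i(\gamma)$ be a centered gaussian process with covariance $\psi^s_{\gamma\wedge\gamma'}$. Let $\rho_s(x,x')$ be the normalized overlap in block $s$, and $\bar\rho_a=w^{-1}\sum_{s:a\sim s}\rho_s$. For $a\le L$ and $1\le p\le\ell$ let $G_{a,p}(x)$ be a centered gaussian process with covariance $\bar\rho_a^{\,p}$. For $t\in[0,1]$ give each row block a Poisson number of rows with mean $tm$. All these objects are independent. For real parameters $y=(y_{a,p})$ define
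\[\mathcal{Z}=\sum_{x,\gamma}v_\gamma\exp\bigg\{\sum_\mu f((Ax)_\mu)+\sum_i\Big(z_i(\gamma)x_i-\frac{\psi^{s(i)}_k}{2}\Big)+N^{3/8}\sum_{a,p}y_{a,p}G_{a,p}(x)\bigg\}\,,\]
and let $\langle\cdot\rangle$ be the corresponding Gibbs measure. The invariance properties of cascades \cite{Book,Mourrat} give three facts. First, at $t=0$ and $y=0$ we have $N^{-1}\E\log\mathcal{Z}=K^{-1}\sum_s\AAA(\psi^s)$. Second, $\gamma\wedge\gamma'$ has law $(p_j)$ under $\E\langle\cdot\rangle$. Third, $\log\mathcal{Z}$ has bounded variance conditionally on the rows, the $G_{a,p}$, and the gaussians at the root of the cascade. With the Efron--Stein and gaussian Poincar\'e inequalities, the third fact gives $\Var\log\mathcal{Z}=O(N)$, uniformly for bounded $\psi$ and $y$.

Now maximize over $(t,\psi,y)$ the function
\[\Xi=\frac1N\E\log\mathcal{Z}-t\big(\alpha\BB_f(\hz)+\epsilon\big)+\frac1{2K}\sum_{s,j}p_jq_j\psi^s_j-N^{-1/4}\sum_{a,p}(y_{a,p}-1)^2\,.\]
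The rows change $N^{-1}\E\log\mathcal{Z}$ by $O(1)$, and the $G_{a,p}$ change it by at most $N^{-1/4}|y|^2/2$. By Lemma~\ref{l:concave}\footnote{Lemma~\ref{l:concave}.} the maximum is attained, with $\psi$ bounded uniformly in $N$. We work at a maximizer.

\emph{Variation in $y$.} Fix $(a,p)$, and regard $\varphi=N^{-3/4}\log\mathcal{Z}$ as a convex function of $y_{a,p}$. Gaussian integration by parts gives $\E\varphi'=y_{a,p}(1-\E\langle\bar\rho_a^{\,p}\rangle)$. This must equal $2(y_{a,p}-1)$, so $y_{a,p}\in[1,2]$. Maximality also gives, for all $r$,
\[\E\varphi(y_{a,p}+r)+\E\varphi(y_{a,p}-r)-2\E\varphi(y_{a,p})\le2r^2\,.\]
Letting $r\to0$ shows $\E\langle(G_{a,p}-\langle G_{a,p}\rangle)^2\rangle\le2$. Convexity and the variance bound give $\E|\varphi'-\E\varphi'|=O(r+N^{-1/4}/r)$ for $0<r\le1$. Since $\varphi'=\langle N^{-3/8}G_{a,p}\rangle$, we conclude that $N^{-3/8}G_{a,p}$ concentrates in $L^1$ under $\E\langle\cdot\rangle$. Integrating by parts against a bounded function of the overlaps yields the Ghirlanda--Guerra identities for $\bar\rho_a^{\,p}$, with errors $o(1)$.

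\emph{Variation in $\psi$.} We may raise $\psi^s_j,\ldots,\psi^s_k$ together without leaving $\CC$. The derivative of $\Xi$ in this direction is nonpositive, which says that
\[\E\big\langle\rho_s\mathbf{1}\{\gamma\wedge\gamma'\ge j\}\big\rangle\ge\sum_{l\ge j}p_lq_l\,.\]
Average over the blocks $s$ with $a\sim s$, and use the law of $\gamma\wedge\gamma'$. For every real $c$ we obtain
\beq\label{e:icx}
\E\big\langle(\bar\rho_a-c)_+\big\rangle\ge\max_{1\le j\le k+1}\sum_{l\ge j}p_l(q_l-c)=\int(q-c)_+\,\hz(dq)\,.
\eeq

\emph{Variation in $t$.} If the maximizer has $t>0$, then differentiating the Poisson weights gives
\beq\label{e:dt}
\frac mN\sum_a\E\log\big\langle e^{f(g_a\cdot x)}\big\rangle\ge\alpha\BB_f(\hz)+\epsilon\,,
\eeq
where $g_a$ is a fresh row from block $a$. Suppose that for every $\ell$ this happens for infinitely many $N$. Along a diagonal subsequence, each array $\bar\rho_a$ converges to one satisfying all the Ghirlanda--Guerra identities, with some overlap law $\nu_a$. By \eqref{e:cavity}, the left-hand side of \eqref{e:dt} tends to $\alpha L^{-1}\sum_a\BB_f(\nu_a)$. By \eqref{e:icx}, $\int_c^1(\nu_a-\hz)(q)\,dq\le0$ for all $c\in[0,1]$. The functions $\Gamma$ are nonnegative and nondecreasing, so Lemma~\ref{l:calculus}\ref{l:calculus.c} gives $\BB_f(\nu_a)\le\BB_f(\hz)$. This contradicts \eqref{e:dt}.

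Thus for some $\ell$ the maximizer has $t=0$ for all large $N$. Lemma~\ref{l:concave} then gives $\max\Xi\le\SE(\zeta)+o(1)$. Evaluate $\Xi$ at $t=1$, $\psi=0$, $y=0$. Replacing the Poisson numbers of rows by their means costs $o(1)$, and $\epsilon$ is arbitrary.
\end{proof}

\section{The equal-area condition}\label{s:area}

\noindent Fix $\alpha$ and $u$. For $\beta\ge0$ and $\zeta\in\MM$, let $V$ and $h$ solve the constraint equation with terminal condition $\beta u$ and measure $\hz$. With $P=P_\zeta$, define
\beq\label{e:Theta}
Y(q)=V_x(q,h_q)\,,\qquad R(q)=\alpha\,\E Y(q)^2\,,\qquad\Theta(t)=\int_0^t\big(R(P(r))-r\big)\,dP(r)\,.
\eeq
Thus $\Theta$ is the signed area between the graphs of $R$ and $P^{-1}$.

\begin{ppn}\label{p:area}
Let $e_0<\EE(\alpha,u)$. There are constants $\beta_0$ and $\Lambda$ such that for every $\eta>0$ one can find $\beta\in[0,\beta_0]$ and $\zeta\in\MM$, supported in $[0,\Lambda]$, with $R\le\Lambda-1$ and the following properties:
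\begin{enumerate}[a.]
\item\label{p:area.a} $\E u(h_1)\ge e_0$;
\item\label{p:area.b} $R(P(\psi))=\psi$ for every atom $\psi$ of $\zeta$;
\item\label{p:area.c} $\Theta(t)\le\Theta(\psi)+\eta$ for every atom $\psi$ of $\zeta$ and every $t\in[0,\Lambda]$.
\end{enumerate}
\end{ppn}

\begin{proof}
Let $\beta_0=1/(\alpha(\EE(\alpha,u)-e_0))$ and $\Lambda=1+\alpha\beta_0^2\|u'\|_\infty^2$. Then $R\le\Lambda-1$ whenever $\beta\le\beta_0$. Consider
\[\JJ(\beta,\zeta)=\alpha\BB_{\beta u}(\hz)+\SE(\zeta)-\alpha\beta e_0\,.\]
By \eqref{e:EE} we have $\JJ\ge\beta/\beta_0$. Let $\JJ_k$ be the minimum of $\JJ$ over $\beta\in[0,\beta_0]$ and measures on $[0,\Lambda]$ with at most $k$ atoms. It is attained, by compactness and Lemma~\ref{l:calculus}. The sequence $\JJ_k$ is nonincreasing and nonnegative, so $\JJ_k-\JJ_{k+1}\to0$. Let $(\beta,\zeta)$ attain $\JJ_k$, and write $\zeta=\sum_jp_j\delta_{\psi_j}$ with distinct atoms and positive masses.

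Since $\JJ(0,\delta_0)=\log2<1$, we have $\beta<\beta_0$. Hence $\partial_\beta\JJ\ge0$, which by Lemma~\ref{l:calculus}\ref{l:calculus.d} is part~\ref{p:area.a}.

Let $q_j=P(\psi_j)$ and $\xi_j=\psi_j-R(q_j)$. By \eqref{e:grad} and Lemma~\ref{l:calculus}\ref{l:calculus.c},
\[\partial\JJ/\partial\psi_j=(Q\xi)_j/2\,.\]
Suppose that the largest entry $\xi_j$ is positive. Then $\psi_j>0$, and Lemma~\ref{l:concave} gives $(Q\xi)_j\ge\xi_j\sum_lQ_{jl}>0$. Lowering $\psi_j$ would decrease $\JJ$. Similarly, if the smallest entry $\xi_j$ is negative, then $\psi_j<\Lambda$ and $(Q\xi)_j<0$, so raising $\psi_j$ would decrease $\JJ$. Hence $\xi=0$, which is part~\ref{p:area.b}.

Finally let $\zeta'=(1-r)\zeta+r\delta_t$ with $t\in[0,\Lambda]$. The implied constants below do not depend on $k$. By Lemma~\ref{l:calculus}\ref{l:calculus.b}, $\|P_{\zeta'}-P\|_\infty=O(r)$, so the distribution function of $\hz$ also changes by $O(r)$ in $L^1$. Put
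\[F(q,\psi)=\frac12\bigg(q\psi-\int_0^\psi P-\int_0^qR\bigg)\,.\]
Apply parts~\ref{l:calculus.b} and~\ref{l:calculus.c} of Lemma~\ref{l:calculus} to both $\AAA$ and $\BB$. This gives
\[\JJ(\beta,\zeta')-\JJ(\beta,\zeta)=\int F(P_{\zeta'}(\psi),\psi)\,\zeta'(d\psi)-\int F(P(\psi),\psi)\,\zeta(d\psi)+O(r^2)\,.\]
The derivative $F_q=(\psi-R(q))/2$ is Lipschitz, and it vanishes at each $(q_j,\psi_j)$ by part~\ref{p:area.b}. The new atom has mass $r$. We may therefore replace $P_{\zeta'}$ by $P$ at a cost $O(r^2)$. Since $F(P(\psi),\psi)=-\Theta(\psi)/2$, we find
\[\JJ(\beta,\zeta')-\JJ(\beta,\zeta)=-\frac r2\Big(\Theta(t)-\int\Theta\,d\zeta\Big)+O(r^2)\,.\]
If $t$ is an atom, the left-hand side is nonnegative. So $\Theta(\psi_j)\le\int\Theta\,d\zeta$ for every $j$, which forces equality. For general $t$ the left-hand side is at least $\JJ_{k+1}-\JJ_k$. Choosing $r$ small and then $k$ large proves part~\ref{p:area.c}.
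\end{proof}

\section{Fronts}\label{s:front}

\noindent Take $(\beta,\zeta)$ from Proposition~\ref{p:area}. In this section and the next, implied constants may depend on $\alpha,u,e_0$, but not on $\eta,\delta,w,L$ or the number of atoms. By Lemmas~\ref{l:calculus} and~\ref{l:response}, $R$ is $O(1)$-Lipschitz. On $[0,\Lambda]$ the same is true of $P$ and $\chi$, and $1/P'=O(1)$.

A \emph{profile} is a nonincreasing sequence $\phi:\mathbb{Z}\to[0,\infty]$. Define
\beq\label{e:coupled}
q_a(\phi)=\frac1w\sum_{s:a\sim s}P(\phi_s)\,,\qquad\tau_s(\phi)=\frac1w\sum_{a:a\sim s}R(q_a(\phi))\,,
\eeq
where $a$ and $s$ now range over all of $\mathbb{Z}$. Telescoping shows that
\beq\label{e:mesh}
0\le q_a-q_{a+1}\le1/w\,,\qquad0\le\tau_s-\tau_{s+1}\le\Lambda/w\,.
\eeq
The atoms of $\zeta$ cut $[0,\infty]$ into finitely many closed intervals, which we call \emph{gaps}. Each endpoint of a gap is $0$, $\infty$, or an atom.

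\begin{ppn}\label{p:front}
Let $\delta>0$. If $\eta$ is small enough and $w$ is large enough, then for each gap $[\psi^-,\psi^+]$ there are an integer $\ell$ and a profile $\phi$ with
\beq\label{e:front}
\phi_s=\psi^+\ \ (s\le0)\,,\qquad\phi_s=\tau_s(\phi)\ \ (1\le s\le\ell)\,,\qquad\phi_s=\psi^-\ \ (s>\ell)\,.
\eeq
All the $\tau_s(\phi)$ lie in the gap. If $\psi^+$ is an atom then $\phi_1\ge\psi^+-\delta$. If $\psi^-$ is an atom then $\phi_\ell\le\psi^-+\delta$.
\end{ppn}

\begin{proof}
By Proposition~\ref{p:area}\ref{p:area.b}, $R(P(\psi^-))\ge\psi^-$ and $R(P(\psi^+))\le\psi^+$. So $\tau$ is an order-preserving map on the profiles with values in the gap. Start from the profile equal to $\psi^+$ for $s\le0$ and $\psi^-$ for $s\ge1$, and apply $\tau$ repeatedly at the sites $1,\ldots,\ell$. The iterates increase to a solution of \eqref{e:front}, with $\phi_1,\ldots,\phi_\ell\in[0,\Lambda]$. Take $\ell$ large in terms of $w$. By monotonicity there is then an $s_0$ with $[s_0-w,s_0+w]\subset[1,\ell]$ and
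\beq\label{e:flat}
\phi_{s_0-w}-\phi_{s_0+w}\le1/w\,.
\eeq
Put $t=\phi_{s_0}$.

Let $\tilde\phi$ be any profile that equals $t^+$ far to the left and $t^-$ far to the right. Interchanging the order of summation gives
\beq\label{e:shift}
\sum_s\tau_s(\tilde\phi)\big(P(\tilde\phi_s)-P(\tilde\phi_{s+1})\big)=\sum_aR(q_a)(q_a-q_{a+1})=\int_{t^-}^{t^+}R(P(r))\,dP(r)+O(1/w)\,,
\eeq
where $q_a=q_a(\tilde\phi)$. The last step is a Riemann sum estimate, using \eqref{e:mesh}.

Suppose $\psi^-$ is an atom, and take $\tilde\phi=\min(\phi,t)$. Only the terms $s_0\le s\le\ell$ contribute to the left-hand side of \eqref{e:shift}. For these, \eqref{e:front} and \eqref{e:flat} give $\tau_s(\tilde\phi)=\phi_s+O(1/w)$. The terms with $s<\ell$ form a Riemann sum of mesh $O(1/w)$, so the left-hand side equals
\[\int_{\phi_\ell}^tr\,dP(r)+\phi_\ell\big(P(\phi_\ell)-P(\psi^-)\big)+O(1/w)\,.\]
Subtracting $\int_{\psi^-}^tr\,dP(r)$ from both sides yields
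\[\int_{\psi^-}^{\phi_\ell}(\phi_\ell-r)\,dP(r)=\Theta(t)-\Theta(\psi^-)+O(1/w)\le\eta+O(1/w)\,.\]
The inequality is Proposition~\ref{p:area}\ref{p:area.c}. Since $P'$ is bounded below, $(\phi_\ell-\psi^-)^2=O(\eta+1/w)$.

If $\psi^+$ is an atom, take $\tilde\phi=\max(\phi,t)$. The terms $0\le s<s_0$ contribute, and $\tau_0(\tilde\phi)=\phi_1+O(1/w)$ by \eqref{e:mesh}. The same computation gives
\[\int_{\phi_1}^{\psi^+}(r-\phi_1)\,dP(r)=\Theta(t)-\Theta(\psi^+)+O(1/w)\le\eta+O(1/w)\,,\]
so $(\psi^+-\phi_1)^2=O(\eta+1/w)$.
\end{proof}

\noindent Moving these fronts along the band gives the schedule of the algorithm.

\begin{cor}\label{c:schedule}
Let $\delta\in(0,1/4)$, let $\eta$ be small enough and $w$ large enough, and let $L\ge1$. There are profiles $\phi^0,\ldots,\phi^T$ such that, for $-w\le s\le L+2w$, the sequence $\phi^l_s$ is nondecreasing in $l$, with $\phi^0_s=0$ and $\phi^T_s=\infty$. Writing $q^l_a=q_a(\phi^l)$, $\tau^l_s=\tau_s(\phi^l)$, and $\tau^{-1}_s=0$, we have the following for $1\le a\le L$ and $1\le s\le K$.
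\begin{enumerate}[(i)]
\item\label{i:small} $q^{l+1}_a-q^l_a\le\delta$.
\item\label{i:causal} If $\phi^{l+1}_s<\infty$, then $\phi^{l+1}_s\le\tau^l_s+2\delta$.
\item\label{i:chi} If $\phi^l_s<\infty$, then $\chi(t)=\chi(\phi^l_s)+O(\delta)$ for all $t\in[\tau^{l-1}_s,\tau^l_s+4\delta]$.
\item\label{i:affine} $w^{-1}\sum_{s:a\sim s}\chi(\phi^l_s)=D(q^l_a)$.
\end{enumerate}
\end{cor}

\begin{proof}
Take the gaps in increasing order. Place the front for the current gap so far to the left that it equals $\psi^-$ on $[-w,L+2w]$. Move it to the right one site at a time until it equals $\psi^+$ on this range, where it then agrees with the starting position of the next front. All the quantities in the statement depend only on this range.

Assume $\Lambda/w\le\delta$. Then \eqref{e:mesh} gives \eqref{i:small}, as well as $\tau^{l+1}_s-\tau^l_s\le\delta$ for $l\ge0$. By Proposition~\ref{p:front} and the monotonicity of $\tau_s$ in $s$, every front satisfies $\phi_s\le\tau_s+\delta$ wherever $\phi_s<\infty$. This gives \eqref{i:causal}. Likewise $\tau_s\le\phi_s+\delta$, except possibly in a first gap $[0,\psi_1]$ whose left endpoint is not an atom. On that gap $\chi$ is constant. This proves \eqref{i:chi} for $l\ge1$. For $l=0$ use that $\tau^0_s=R(0)$ is at most the smallest atom. Finally, all values of $\phi^l$ lie in one gap, and $D$ is affine on the image of that gap under $P$. So \eqref{i:affine} follows from $\chi=D\circ P$.
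\end{proof}

\section{Message passing along the fronts}\label{s:amp}

\subsection{State evolution}
Let $A$ be a block matrix with $m/n\to\alpha_0$. Give each column $i$ and each row $\mu$ a private standard gaussian vector, $\varpi_i$ or $\varpi_\mu$, of fixed dimension. Let $F^l_s$ and $G^l_a$ be smooth bounded functions with bounded derivatives. For $i$ in block $s$, $\mu$ in block $a$, and $l=0,\ldots,T$, define
\beq\label{e:amp}
\begin{aligned}
x^l_i&=F^l_s(z^0_i,\ldots,z^{l-1}_i,\varpi_i)\,,&\qquad r^l_\mu&=(Ax^l)_\mu-\sum_{j<l}\mathsf{b}^{l,j}_ay^j_\mu\,,\\
y^l_\mu&=G^l_a(r^0_\mu,\ldots,r^l_\mu,\varpi_\mu)\,,& z^l_i&=(A^{\mathsf t}y^l)_i-\sum_{j\le l}\mathsf{c}^{l,j}_sx^j_i\,.
\end{aligned}
\eeq
The coefficients come from the following recursion. Let $(\mathsf{z}^l_s)_l$ and $(\mathsf{r}^l_a)_l$ be centered gaussian vectors independent of the private ones. Obtain $\mathsf{x}^l_s$ and $\mathsf{y}^l_a$ from them by applying $F^l_s$ and $G^l_a$. Set
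\beq\label{e:se}
\begin{aligned}
\E\,\mathsf{r}^l_a\mathsf{r}^j_a&=\frac1w\sum_{s:a\sim s}\E\,\mathsf{x}^l_s\mathsf{x}^j_s\,,&\qquad
\mathsf{b}^{l,j}_a&=\frac1w\sum_{s:a\sim s}\E\,\frac{\partial\mathsf{x}^l_s}{\partial\mathsf{z}^j_s}\,,\\
\E\,\mathsf{z}^l_s\mathsf{z}^j_s&=\frac{\alpha_0}w\sum_{1\le a\le L:a\sim s}\E\,\mathsf{y}^l_a\mathsf{y}^j_a\,,&
\mathsf{c}^{l,j}_s&=\frac{\alpha_0}w\sum_{1\le a\le L:a\sim s}\E\,\frac{\partial\mathsf{y}^l_a}{\partial\mathsf{r}^j_a}\,.
\end{aligned}
\eeq
The \emph{state evolution theorem} states that, in each block, the joint empirical law of the iterates \eqref{e:amp} converges in probability to the law of the corresponding variables in \eqref{e:se}, in the Wasserstein distance $W_2$. It originates in \cite{Bolthausen,BM}. The version with blocks, side information, and vector-valued iterates, which covers dependence on the past, is in \cite{JM}. See \cite{BMN} for the removal of nondegeneracy assumptions.

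\subsection{The algorithm}

\begin{ppn}\label{p:amp}
Let $(\beta,\zeta)$, $\delta$, $w$, $L$ be as in Corollary~\ref{c:schedule}, and let $A$ be a block matrix with $m/n\to\alpha_0\in(0,\alpha]$. There is an algorithm running in time $O(n^2)$ that outputs $x\in\cube^{Kn}$ such that, with high probability, the empirical law of the entries of $Ax$ is within $W_2$-distance $O(\delta)$ of the law of $h_1$.
\end{ppn}

\begin{proof}
Let $B$ be the Brownian motion driving $H$, and $B'$ the one driving $h$. Integration by parts gives
\beq\label{e:target}
h_1=B'_1+\int_0^1\hz(q)Y(q)\,dq=B'_1+D(0)Y(0)+\int_0^1D(q)\,dY(q)\,.
\eeq
We will arrange that the correction term in the formula for $r^T$ reproduces the last two terms.

\emph{Smoothing.} Fix $\epsilon>0$. It will tend to zero with the schedule fixed, and $o(1)$ refers to that limit. Approximate $X(\infty)$ within $\epsilon$ in $L^2$ by a smooth function $\tilde X\in[-1,1]$ of finitely many values of $B$, with bounded derivatives. Approximate $Y(1)$ in the same way by a bounded $\tilde Y$. Let $\tilde X(t)$ and $\tilde Y(q)$ be the Doob martingales of these variables. Each of their values is again a smooth function, with bounded derivatives, of finitely many past values of the Brownian motion.

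Put $\tilde P(t)=\E\tilde X(t)^2$ and $\tilde R(q)=\alpha\E\tilde Y(q)^2$. Define $\tilde q^l_a$ and $\tilde\tau^l_s$ by \eqref{e:coupled}, using $\tilde P$, $\tilde R$, and the same profiles $\phi^l$. These are nondecreasing in $l$, and they differ from $q^l_a$ and $\tau^l_s$ by $o(1)$. We may assume $|\tilde\tau^l_s-\tau^l_s|\le\delta$. Throughout, $\Delta$ denotes the increment from $l-1$ to $l$, and all quantities at $l=-1$ are zero.

\emph{Rows.} A row in block $a$ regards $r^l$ as the value of $B'$ at time $\tilde q^l_a$. It fills in intermediate values using private Brownian bridges, and outputs
\[y^l=\tilde Y(\tilde q^l_a)\,.\]

\emph{Columns.} A column in block $s$ adds to $(z^l)_l$ a private gaussian sequence with independent increments, whose variance at step $l$ is
\[\tilde\tau^l_s-\frac{\alpha_0}{\alpha w}\sum_{1\le a\le L:a\sim s}\tilde R(\tilde q^l_a)\,.\]
This is nonnegative and nondecreasing in $l$. It makes up for the rows missing at the ends of the band, and for $\alpha_0\le\alpha$. For each $l$ with $\phi^l_s<\infty$, the column regards the resulting sum as the increment of $B$ over $[3\delta,3\delta+\tilde\tau^l_s]$. It ignores the fields with $\phi^l_s=\infty$. All remaining randomness in $B$ is private: the path on $[0,3\delta]$, the bridges, and the path after the last increment used. The column outputs
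\[x^l=\tilde X(\phi^l_s)\,.\]
This depends only on $z^0,\ldots,z^{l-1}$ and private randomness. When $\phi^l_s<\infty$ that follows from Corollary~\ref{c:schedule}\eqref{i:causal}. When $\phi^l_s=\infty$ it holds because all later fields are ignored. Only finitely many private gaussians are needed, so we have defined an iteration of the form \eqref{e:amp}.

\emph{Covariances.} By induction in \eqref{e:se}, the reconstructed paths are standard Brownian motions. Indeed, if this holds so far, the martingale property gives, for $j\le l$,
\[\E\,\mathsf{x}^l_s\mathsf{x}^j_s=\tilde P(\phi^j_s)\,,\qquad\alpha\,\E\,\mathsf{y}^l_a\mathsf{y}^j_a=\tilde R(\tilde q^j_a)\,.\]
So $\mathsf{r}^l_a$ has independent increments and variance $\tilde q^l_a$. Likewise $\mathsf{z}^l_s$, together with its private supplement, has independent increments and variance $\tilde\tau^l_s$.

\emph{The correction term.} By state evolution and summation by parts, the entries of $Ax^T$ in row block $a$ have the limiting law of
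\beq\label{e:output}
B'(\tilde q^T_a)+\sum_{l<T}\Big(\frac1w\sum_{s:a\sim s}\lambda^l_s\Big)\Delta\mathsf{y}^l_a\,,
\eeq
where $\lambda^l_s$ is the expected derivative of $\mathsf{x}^T_s=\tilde X$ with respect to the increment $\Delta\mathsf{z}^l_s$. For $a\sim s$ we have
\beq\label{e:dy}
\alpha\,\E(\Delta\mathsf{y}^l_a)^2\le w\,\Delta\tilde\tau^l_s\,.
\eeq
In particular, terms with $\Delta\tilde\tau^l_s=0$ vanish whatever their coefficient. If $\phi^l_s=\infty$ then $\lambda^l_s=0=\chi(\phi^l_s)$. In the remaining case let $I=[3\delta+\tilde\tau^{l-1}_s,3\delta+\tilde\tau^l_s]$, and let $B(I)$ be the increment of $B$ over $I$. Gaussian integration by parts and \eqref{e:response} give
\[\lambda^l_s=\frac{\E[\tilde XB(I)]}{|I|}\,,\qquad\bigg|\lambda^l_s-\frac1{|I|}\int_I\chi\bigg|\le\frac{\epsilon}{|I|^{1/2}}\,.\]
By \eqref{e:dy}, these errors contribute $o(1)$ in $L^2$ to \eqref{e:output}. By Corollary~\ref{c:schedule}\eqref{i:chi}, the average of $\chi$ over $I$ is $\chi(\phi^l_s)+O(\delta)$. By Corollary~\ref{c:schedule}\eqref{i:affine}, the variable \eqref{e:output} therefore equals
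\[B'(\tilde q^T_a)+\sum_{l<T}\big(D(q^l_a)+O(\delta)\big)\Delta\mathsf{y}^l_a+o(1)\,.\]
The increments $\Delta\mathsf{y}^l_a$ are orthogonal and $\|Y(1)\|_2=O(1)$. Hence the deterministic $O(\delta)$ errors contribute $O(\delta)$ in $L^2$, however large $T$ is. We may now remove the tildes at a cost $o(1)$. Since $D$ is $1$-Lipschitz, Corollary~\ref{c:schedule}\eqref{i:small} shows that the result is within $O(\delta)$ of \eqref{e:target} in $L^2$.

Finally, output the vector $x$ of signs of $x^T$. The limiting mean square distance between $x$ and $x^T$ is $\E(1-|\tilde X|)^2\le\epsilon^2$, and $\|A\|$ is bounded with high probability. Taking $\epsilon$ small finishes the proof.
\end{proof}

\begin{cor}\label{c:band}
In the model \eqref{e:band}, let $b<1$, $e_0<\EE(\alpha/(1-b),u)$, and $\delta>0$. There are $\beta\ge0$ and $\zeta\in\MM$ with $\E u(h_1)\ge e_0$, and an algorithm running in time $O(N^2)$, with the following property. With high probability, the output $x\in\cube^N$ is such that the empirical law of $Ax$ is within $W_2$-distance $\delta$ of the law of $h_1$.
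\end{cor}

\begin{proof}
By continuity choose $\alpha_1>\alpha/(1-b)$ with $e_0<\EE(\alpha_1,u)$. Apply Propositions~\ref{p:area} and~\ref{p:amp} with density $\alpha_1$, and a smaller $\delta$, to the matrix $A'$ of Lemma~\ref{l:block}. Set the remaining spins to $+1$. Since $|(A-A')x|^2=O(N/w)$, it suffices to take $w$ large.
\end{proof}

\section{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:opt}]
Part~\ref{t:opt.b} follows from Corollary~\ref{c:band}, since $u$ is Lipschitz. For part~\ref{t:opt.a}, consider first the block model. The quantity $\beta M\max\mathcal{U}$ is at most the log-partition function in Proposition~\ref{p:upper} with $f=\beta u$. Changing one row changes $\max\mathcal{U}$ by $O(1/M)$, so it concentrates about its mean. Optimizing over $(\beta,\zeta)$ proves the claim for block models, including $b=1$. For $b<1$, passing to the matrix $A'$ of Lemma~\ref{l:block} changes $\mathcal{U}$ by $O(w^{-1/2})$ uniformly in $x$, and does not decrease the density. Let $w\to\infty$.
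\end{proof}

\noindent To satisfy every constraint we need two more facts. The first says that a small sacrifice in density buys a positive margin. Let $c$ be the midpoint of $U$ if $U$ is bounded, and any interior point otherwise. For $\rho\in(1/2,1)$ let
\[U_\rho=c+\rho(U-c)\,,\qquad u_\rho(x)=u_U\big(c+(x-c)/\rho\big)\,.\]

\begin{lem}\label{l:margin}
If $\alpha<\alpha_c(U)$, then $\EE(\alpha,u_\rho)=0$ for $\rho$ close enough to $1$.
\end{lem}

\begin{proof}
Fix $\beta>0$ and $\nu=\hz$. Let $D_0=\int_0^1\nu(t)\,dt>0$ and $\sigma=(1-\rho)^{1/2}$. By Lemma~\ref{l:calculus}\ref{l:calculus.e}, $\mathsf{C}=-\BB_{\beta u_U}(\nu)$ is the minimal expected sum of a terminal penalty and a running cost. Define $\mathsf{C}_\rho$ likewise from $u_\rho$. The constants below do not depend on $\beta$, $\nu$, or $\rho$.

With probability bounded below, $\dist(B_1,U)\ge2$. On this event, either the terminal penalty is $\beta$, or the total drift has size at least $1$. In the second case the running cost is at least $1/(2D_0)$, by Cauchy--Schwarz. Thus
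\beq\label{e:cost}
\min(\beta,1/D_0)=O(\mathsf{C})\,.
\eeq

Let $t_0=1-\rho^2$. Let $\hat v$ be the optimal drift for $\mathsf{C}$, driven by the Brownian motion $(B_{t_0+\rho^2s}-B_{t_0})/\rho$, and let $\hat h$ be its endpoint. Use no drift before time $t_0$, and afterwards use $v_{t_0+\rho^2s}=\hat v_s/\rho$. Since $\nu(t_0+\rho^2s)\ge\nu(s)$, the running cost does not increase. The endpoint is
\[c+\rho(\hat h-c)-\xi\,,\qquad\xi=(1-\rho)c-B_{t_0}\,,\qquad\E\xi^2=O(\sigma^2)\,.\]
This already shows $\mathsf{C}_\rho\le\mathsf{C}+O(\sigma\beta)$. Alternatively, cancel $\xi$ by adding the drift $\xi\nu(t)/\int_{t_0}^1\nu$ on $[t_0,1]$. Use $\int_{t_0}^1\nu\ge\rho^2D_0$ and $(v+v')^2\le(1+\sigma)v^2+(1+1/\sigma)v'^2$. This gives $\mathsf{C}_\rho\le(1+\sigma)\mathsf{C}+O(\sigma/D_0)$. Combining the two bounds with \eqref{e:cost} yields $\mathsf{C}_\rho\le(1+O(\sigma))\mathsf{C}$.

Choose $\alpha_1\in(\alpha,\alpha_c(U))$. For $\rho$ near $1$ we get $\alpha\mathsf{C}_\rho\le\alpha_1\mathsf{C}\le\SE(\zeta)$ for all $(\beta,\zeta)$. Hence $\EE(\alpha,u_\rho)\ge0$, and the reverse inequality holds because $u_\rho\le0$.
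\end{proof}

\noindent The second fact is that a few reserved columns can correct any error of small euclidean norm. Let $1/\theta$ be an integer, and let $\hat A$ consist of the columns of $A$ whose indices are multiples of $1/\theta$.

\begin{lem}\label{l:repair}
Let $\gamma\in(0,1)$. For every sufficiently small $\theta$ there is $\eta>0$ such that the following holds with high probability. Given any $e\in\R^M$ with $|e|^2\le\eta N$, a polynomial-time algorithm finds, with high probability, a sign vector $\hat x$ with $\|\hat A\hat x-e\|_\infty\le\gamma$.
\end{lem}

\begin{proof}
We first show that for some $C=C(\alpha,b,\theta)$, with high probability,
\beq\label{e:dual}
N^{1/2}|y|\le C\big(\|\hat A^{\mathsf t}y\|_1+\|y\|_1\big)\quad\text{for all }y\in\R^M\,.
\eeq
For a unit vector $y$, the entries of $\hat A^{\mathsf t}y$ are independent gaussians. Their variances are at most $1/d$ and have sum $\theta+o(1)$. So $\|\hat A^{\mathsf t}y\|_1$ has mean at least $\frac34\theta d^{1/2}$, and it is a $1$-Lipschitz function of $g$. It therefore exceeds $\frac12\theta d^{1/2}$ except with probability $e^{-c_1N}$. Also $\|\hat A\|=O(1)$ with high probability. A net argument now gives $\|\hat A^{\mathsf t}y\|_1\ge\frac14\theta d^{1/2}|y|$ for all $y$ with at most $k=\lfloor c_2N\rfloor$ nonzero entries, where $c_2>0$ is small. Split a general $y$ as $y'+y''$, with $y'$ carrying the $k$ largest entries in absolute value. Then $|y''|\le\|y\|_1/k^{1/2}$, and
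\[\tfrac14\theta d^{1/2}|y'|\le\|\hat A^{\mathsf t}y\|_1+O(N^{1/2})|y''|\,.\]
This proves \eqref{e:dual}.

For small $\eta$ it follows that $e\cdot y\le\|\hat A^{\mathsf t}y\|_1+\frac\gamma4\|y\|_1$ for all $y$. The right-hand side is the support function of $\{\hat Av+e':\|v\|_\infty\le1,\ \|e'\|_\infty\le\gamma/4\}$, so $e$ belongs to this set. Linear programming therefore finds $v$ with $\|v\|_\infty\le1$ and $\|\hat Av-e\|_\infty\le\gamma/2$.

We round $v$ using the theorem of Lovett and Meka \cite[Theorem~4]{LM}. It applies to vectors $a_1,\ldots,a_M\in\R^j$, a point of $[-1,1]^j$, and a number $\lambda\ge0$ with $Me^{-\lambda^2/16}\le j/16$. In polynomial time, and with probability bounded below, it moves the point within the cube so that at least half of the coordinates are within $N^{-2}$ of $\pm1$, while the inner product with each $a_\mu$ changes by at most $\lambda|a_\mu|$. Success can be checked, so failed attempts can be repeated.

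Apply this repeatedly to the coordinates not yet within $N^{-2}$ of $\pm1$. By a union bound, with high probability every row of $\hat A$ has squared norm $O((j/d)\log(3M/j))$ on every set of $j$ columns. A round with $j$ free coordinates thus changes each entry of $\hat Av$ by $O((j/d)^{1/2}\log(3M/j))$. The number $j$ starts at most at $\theta N$ and at least halves in each round. The total change, including the final rounding to signs, is $O(\theta^{1/2}\log(1/\theta))$, with a constant depending only on $\alpha$ and $b$. This is at most $\gamma/2$ for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sat}]
If $\alpha>\alpha_c(U)$ then $\EE(\alpha,u_U)<0$. A solution has $\mathcal{U}(x)=0$, so Theorem~\ref{t:opt}\ref{t:opt.a} rules it out.

Now suppose $\alpha/(1-b)<\alpha_1<\alpha_c(U)$. Choose $\rho$ by Lemma~\ref{l:margin} so that $\EE(\alpha_1,u_\rho)=0$. Choose $\gamma\in(0,1)$ so that $U$ contains the $2\gamma$-neighborhood of $U_\rho$. Then choose $\theta$ so small that Lemma~\ref{l:repair} applies, that $\alpha/((1-b)(1-\theta))\le\alpha_1$, and that $U$ contains the $\gamma$-neighborhood of $U'=(1-\theta)^{1/2}U_\rho$. Let $\eta$ be given by Lemma~\ref{l:repair}.

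Let $\check A$ consist of the unreserved columns. Up to a factor $(1-\theta)^{1/2}+o(1)$ and $O(1)$ shifts of the windows, it is a band matrix with bandwidth $b$ and density $\alpha/(1-\theta)$. Apply Corollary~\ref{c:band} to it, with $u=u_\rho$ and $e_0=-\delta$. This gives a sign vector $\check x$ and a diffusion $h$ with $\E u_\rho(h_1)\ge-\delta$. In particular $\dist(h_1,U_\rho)\to0$ in probability as $\delta\downarrow0$.

We claim that the convergence also holds in $L^2$. If $U$ is a half-line, then $V(q,\cdot)$ is monotone, so the drift points towards $U$ and $\dist(h_1,U_\rho)\le\dist(B'_1,U_\rho)$. If $U$ is bounded, then $V(q,\cdot)$ is symmetric about $c$, and $(x-c)V_x\le0$ by the maximum principle. So $|h_1-c|$ is stochastically dominated by $|B'_1-c|$. In both cases $\E\dist(h_1,U_\rho)^4$ is bounded independently of $\delta$, which proves the claim.

Let $e$ be the vector that moves each entry of $\check A\check x$ to the nearest point of $U'$. For small $\delta$, the claim and Corollary~\ref{c:band} give $|e|^2\le\eta N$ with high probability. Lemma~\ref{l:repair} supplies signs $\hat x$ for the reserved columns such that every entry of $\check A\check x+\hat A\hat x$ is within $\gamma$ of $U'$, and hence lies in $U$.
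\end{proof}

\end{document}
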